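\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Cor}[Theo]{Corollary}
\newtheorem{Lem}[Theo]{Lemma}
\newcommand{\K}{\mathbb{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\dlog}{d\log}

\begin{document}
\title{On polygonal billiards with the lattice property}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that only finitely many angles occur in polygons with the lattice
property, once the number of sides is fixed and the angles are bounded away
from zero.
\end{abstract}

\maketitle

A polygon whose angles are rational multiples of $\pi$ unfolds to a translation
surface $(X,\omega)$. It has the lattice property if this is a Veech surface,
that is, if the derivatives of its affine automorphisms form a lattice in
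$\mathrm{SL}_2(\R)$. Veech \cite{Vee} showed that in such a polygon every
billiard direction is periodic or uniquely ergodic, and one would like to know
which polygons these are. The work of Kenyon and Smillie \cite{KS}, completed
by Schlage-Puchta \cite{SP}, gives the following answer in one case.

\begin{Theo}
An acute scalene rational triangle has the lattice property exactly when its
angles are proportional to $(3,4,5)$, $(3,5,7)$ or $(2,3,4)$.
\end{Theo}

Larsen, Norton and Zykoski \cite{LNZ} later settled the triangles with an angle
of at least $3\pi/4$, and Angdinata et al.\ \cite{Ang} excluded all but a
proportion $n^{-1+o(1)}$ of the obtuse triangles of denominator $n$. These
results rest on criteria involving the angles alone. With four or more sides
the angles no longer determine the shape, and the lattice property may appear
for special side lengths. This happens for L-shaped tables \cite{McM} and for
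the quadrilaterals of \cite{BM} and \cite{EMMW}. Here we prove a finiteness
theorem for any number of sides and arbitrary side lengths.

\begin{Theo}\label{main}
Let $\mathcal A_k$ be the set of all $(a_1,\ldots,a_k)$ such that some $k$-gon
with angles $\pi a_1,\ldots,\pi a_k$ has the lattice property. Then every
accumulation point of $\mathcal A_k$ has rational coordinates, and at least one
of them is $0$.
\end{Theo}

\begin{Cor}
For every $k$ and $\delta>0$, only finitely many angles occur in $k$-gons with
the lattice property all of whose angles are at least $\delta$.
\end{Cor}

Neither restriction can be omitted, as the regular polygons and Veech's
triangles $(\pi/n,\pi/n,\pi-2\pi/n)$ show. The unfoldings in the corollary have
bounded genus, so by \cite[Corollary 1.6]{EFW} they generate only finitely many
Teichm\"uller curves with trace field of degree greater than $2$. Our proof
gives no explicit bound, and it does not classify the polygons with a very
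small angle.

Consider more generally a flat sphere $Y$ with cone angles $2\pi a_l\in2\pi\Q$
at points $z_l\in\C$, such as the double of a polygon or the surface of a
polyhedron. Its denominator $n$ is the least common denominator of the $a_l$.
Its unfolding is the Riemann surface $X$ of $\omega=\prod(z-z_l)^{a_l-1}dz$, a
cyclic cover of degree $n$. Theorem \ref{main} is a special case of the
following.

\begin{Theo}\label{sphere}
Let $Y_\nu$ be flat spheres with at most $k$ cone points, whose unfoldings are
Veech surfaces and whose denominators tend to infinity. If the $a_l$ converge,
then their limits are rational and one of the limits is $0$.
\end{Theo}

The main results which we quote are listed in the next lemma. For $|t|<1$ let
$X_t$ be the surface $X$ with the complex structure in which
$\omega+t\bar\omega$ is holomorphic, and let $L\subset H^1(X,\C)$ be spanned by
$\omega$ and $\bar\omega$.

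\begin{Lem}\label{facts}
\begin{enumerate}
\item If $(X,\omega)$ is a Veech surface, then $L$ is defined over a totally
real number field, and each Galois conjugate $L^\sigma$ meets $H^{1,0}(X_t)$ in
a line, for every $t$.
\item In this case let $A$ be the quotient of the Jacobian with
$H^1(A)=\sum L^\sigma$, and $X'$ the normalization of the image of $X$ in $A$.
Then $\omega$ descends to $X'$ and makes it a Veech surface.
\item For a smooth projective family over a smooth connected variety, the
monodromy on $H^1$ is semisimple. A class of type $(1,0)$ with finite monodromy
orbit remains of type $(1,0)$ under parallel transport.
\item For a closed subvariety $V\subset\mathbb G_m^N$ over $\bar\Q$, the points
of $V$ of sufficiently small height lie in finitely many torsion cosets
contained in $V$.
\item A morphism of complex varieties is a topological fibre bundle over a
dense Zariski open subset of the target.
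\end{enumerate}
\end{Lem}
{\em Proof:} The first two statements are due to M\"oller \cite{Mo1,Mo2}; $X'$
is the primitive surface covered by $X$. The third is Deligne's semisimplicity
theorem together with his theorem of the fixed part \cite[\S4]{Del}. The fourth
is due to Zhang \cite{Zha}, and the fifth to Verdier \cite{Ver}. \qed

\medskip
The criterion of Mirzakhani and Wright \cite{MW}, on which \cite{LNZ} and
\cite{Ang} rely, uses statement 1 to first order in $t$. We shall use it to all
orders. Most conjugates of $\omega$ stay holomorphic to very high order. They
have the form $g^s\beta$ for so many exponents $s$ that we may treat $s$ as a
variable and study $s\to\infty$ by formal stationary phase. This excludes
irrational limits. For a rational limit it produces an algebraic family in
which most conjugates of $\omega$ stay holomorphic. A height argument then
shows that $\omega$ does so too, and this forces an angle to tend to $0$.

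Fix a non-principal ultrafilter on the indices $\nu$. Limits and the words
``almost all $\nu$'' refer to it, and we suppress $\nu$. Let $T$ be the deck
transformation of $X\to Y$ with $T^*\omega=\zeta\omega$, $\zeta=e^{2\pi i/n}$.

We begin by reducing to the case $X=X'$. The map $T$ descends to $X'$, and
$Y'=X'/T$ is a flat sphere with denominator $n$ and unfolding $X'$. Let $D_0$
be the degree of $Y\to Y'$. Above a cone point of $Y'$ with denominator $n_l$,
every point which is not a cone point has ramification index $n_l\geq2$. By
the Riemann--Hurwitz formula $Y'$ therefore has at most $k+3$ cone points. It
has at least three, and since the sum of its $a_l$ is an integer, two of the
$n_l$ tend to infinity. Three such points give
$2D_0-2\geq 3D_0-3k-D_0(\frac18+\frac18+\frac12)$, so $D_0\leq12k$. Hence the
theorem for $Y'$ implies it for $Y$. From now on $X$ maps birationally onto its
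image in $A$.

Next we separate the variable part of the angles. The vectors $l\in\Z^k$ for
which $\langle l,a\rangle$ has bounded denominator form a saturated sublattice
containing $(1,\ldots,1)$. On it $\langle l,a\rangle$ is constant for almost
all $\nu$. If $E_1,\ldots,E_d$ is a basis of the orthogonal lattice, then
$d\geq1$ and
\[
a=a^0+\theta_1E_1+\cdots+\theta_dE_d
\]
with $a^0\in\Q^k$ fixed. Here $\theta\in\Q^d$ is bounded, and the denominator
of $\langle l,\theta\rangle$ tends to infinity for each nonzero $l\in\Z^d$. Put
$\vartheta=\lim\theta$. After changing $a^0$ we have
\[
\text{either}\quad\vartheta\notin\Q^d\quad\text{or}\quad\vartheta=0.
\]
Let $C$ be the Riemann surface of $\eta=\prod(z-z_l)^{a_l^0-1}dz$, and put
$g_i=\prod(z-z_l)^{E_{il}}$ and $g^s=\prod g_i^{s_i}$. Then
$\omega=g^\theta\eta$. Let $S\subset C$ be the set of zeros and poles of the
$g_i$, and $e_p=(\ord_pg_i)_i$ for $p\in S$. The $e_p$ span $\R^d$ and have sum
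$0$. The form $\eta$ has no pole outside $S$, and the angle below $p\in S$ is a
fixed positive multiple of $\ord_p\eta+1+\langle\theta,e_p\rangle$. The Riemann
surface $\tilde X$ of $g^\theta$ over $C$ covers both $C$ and $X$, and both
coverings are unramified away from the points above $S$. The deck group
$\Gamma$ of $\tilde X\to C$ acts on $\omega$ by a character $\chi$ whose order
tends to infinity.

For $r\in\R^d$ let $\cO(r)$ be the sheaf of functions $h$ on $C$ which are
regular outside $S$ and satisfy $\ord_ph+\langle r,e_p\rangle\geq0$ on $S$. Its
degree is negative unless all $\langle r,e_p\rangle$ are integers, and
$\cO(r')\subset\cO(r)$ for $r'$ near $r$. Put
$\Omega(r)=\Omega^1_C(S)\otimes\cO(r)$ and $r_j=r-2j\vartheta$. We call $r$
{\em regular} if $\langle r_j,e_p\rangle\notin\Z$ for all $j\in\Z$ and $p\in S$.

Now we consider the conjugates of $\omega$. Let
$\sigma\in\mathrm{Gal}(\bar\Q/\Q)$ raise roots of unity to the power $b$. The
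eigenlines of $T$ in $L^\sigma$ are the $\sigma$-conjugate of $\C\omega$ and
its complex conjugate. By statement 1, one of them is spanned by a holomorphic
form $\omega^\sigma$. Its eigenvalue is $\zeta^{\pm b}$, so
\[
\omega^\sigma=g^s\beta,\qquad s\equiv\pm b\theta\pmod{\Z^d},\qquad
\beta\in H^0(C,\Omega(s)).
\]
Moreover $[\omega^\sigma]+\epsilon_\sigma(t)[\overline{\omega^\sigma}]$ is of
type $(1,0)$ on $X_t$ for a holomorphic function $\epsilon_\sigma$. Since $T$
maps $X_t$ holomorphically to $X_{\zeta^2t}$, we have
$\epsilon_\sigma(\zeta^2t)=\zeta^{\pm2b}\epsilon_\sigma(t)$. Thus for fixed $J$
we get $\epsilon_\sigma=O(t^J)$ outside a set of $\sigma$ whose Haar measure
tends to $0$. Also $b\theta$ becomes equidistributed modulo $\Z^d$. Indeed, by
the formula for Ramanujan sums, its $l$-th Fourier coefficient is at most
$1/\varphi(q)$ in modulus, where $q$ is the denominator of
$\langle l,\theta\rangle$.

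We describe the family $\tilde X_t$ formally in $t$. Choose a general point
$P\in C$ with coordinate $x=z-z(P)$, put $U=C\setminus\{P\}$, and rescale so
that $g_i(P)=1$. The group $\Gamma$ acts on the family, multiplying $t$ by
$\chi^2$, so
\[
u=tg^{-2\theta}
\]
is invariant. Over the affine curve $U$ the family, with the points above $S$
marked, is equivariantly trivial. The functions regular above $P$ are then the
power series in $t$ and
\[
\xi=x+\sum_{j\geq1}u^jv_j(x),\qquad v_j\in\C((x)).
\]
Successively for $j=1,2,\ldots$ we may alter $v_j\partial_x$ by a field regular
at $P$ and by a section of $T_C(-S)\otimes\cO(-2j\theta)$ over $U$. By
Riemann--Roch we may thus take the $v_j$ to be polynomials in $1/x$ of bounded
degree. The Kodaira--Spencer class $\bar\omega/\omega$ pairs nontrivially with
$\omega^2$, that is,
\begin{equation}\label{res}
\operatorname{Res}_P(v_1\eta^2/dx)\neq0.
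\end{equation}

Let $\K$ be the ultrapower of $\C$. It is algebraically closed and has the
cardinality of $\C$, and whenever we use absolute values or analysis over $\K$
we identify it with $\C$ by a fixed isomorphism. The data
$C,S,g,\eta,P,\theta,v_j$ have bounded degree and so define data over $\K$,
while $\vartheta$ remains a real vector. By {\L}o\'s's theorem, an algebraic
statement of bounded degree holds over $\K$ if and only if it holds for almost
all $\nu$. Near a point $Q\notin S$ we read $g^s$ as the binomial series of
$(g/g(Q))^s$.

For regular $r$, a {\em solution of type $r$} is a series
\[
\Psi=\int g^s\beta+g^s\sum_{j\geq1}u^jh_j,\qquad
0\neq\beta\in H^0(C,\Omega(r)),\quad h_j\in H^0(U,\cO(r_j)),
\]
which is regular at $P$, that is, a power series in $\xi$ and $t$. It is a
{\em polynomial solution} if $s$ is a vector of indeterminates and $\beta$ and
the $h_j$ are polynomials in $s$.

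Let $k_0\subset\K$ be a countable field of definition of our data. Call a
sequence $\sigma=(\sigma_\nu)$ {\em generic} if
$\ord_0\epsilon_\sigma\to\infty$ and the coordinates of its exponent $s$,
chosen bounded, are algebraically independent over $k_0$. These are countably
many conditions, and each fails on sets whose measure tends to $0$. For a
polynomial condition this follows from equidistribution, after scaling the
largest coefficient to $1$ and passing to the limit. By a diagonal argument,
generic $\sigma$ exist in any sequence of sets of measure bounded below. They
also exist with $b\theta$ tending to any prescribed point modulo $\Z^d$.

\begin{Lem}\label{exist}
If $\sigma$ is generic and its exponent tends to a regular $r$, then
$\omega^\sigma$ is the value at this exponent of the form $g^s\beta$ of a
polynomial solution of type $r$. In particular, for every regular $r$ there is
a polynomial solution of type $r$ or of type $-r$.
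\end{Lem}
{\em Proof:} For each $J$ and almost all $\nu$, the class of $\omega^\sigma$ is
represented modulo $t^J$ by a holomorphic form on $\tilde X_t$. Over $U$ its
coefficients of $t^j$, $0<j<J$, are exact. Their primitives may be taken of the
form $g^{s-2j\theta}h_j$ with $h_j$ in $\cO(s-2j\theta)=\cO(r_j)$. This gives a
solution over $\K$.

Regularity at $P$ prescribes the principal part of $h_j$ linearly in terms of
$\beta,h_1,\ldots,h_{j-1}$, with coefficients in $k_0[s]$. Since
$H^0(C,\cO(r_j))=0$, it determines $h_j$ and imposes linear equations over
$k_0[s]$ on $\beta$. As $s$ is generic, their solutions over $\K$ are spanned
by solutions over $k_0[s]$. \qed

\medskip
Let $m\leq\infty$ be the supremum of all $J$ for which there are series
\[
f^{(i)}=\log g_i+\sum_{j\geq1}u^jf^{(i)}_j,\qquad
f^{(i)}_j\in H^0(U,\cO(-2j\vartheta)),\quad 1\leq i\leq d,
\]
regular at $P$ modulo $t^J$. Fix such series for $J=m$. This is possible for
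$m=\infty$ as well, because the choices modulo $t^J$ form finite-dimensional
affine spaces. For $e\in\Z^d$ put $G=g^e$ and
$f=\sum e_if^{(i)}=\log G+\sum u^jf_j$. Avoiding finitely many proper
subspaces, we choose $e$ with the following properties: $\dlog G$ has a pole at
each point of $S$; it does not vanish at $P$; and if $m<\infty$, then
\[
f=(\text{regular at }P)+u^m\rho(x)+O(t^{m+1}),
\]
where $\rho$ is not the principal part of a section of $\cO(-2m\vartheta)$ over
$U$.

Let $R$ be the divisor of zeros of $\dlog G$. The {\em jet} of a form is its
restriction to $R$, counted with multiplicity. Since
$\Omega(r)(-R)\cong\cO(r)$, a section of $\Omega(r_j)$ over $U$ is determined
by its principal part at $P$ and its jet, if $r$ is regular.

Given a polynomial solution, choose $s_0\in\K^d$ with $\beta(s_0)\neq0$ and put
$s=s_0+\lambda e$. The differential of $\Psi$ at fixed $t$ is
\[
\alpha=e^{\lambda f}g^{s_0}\gamma,\qquad
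\gamma=\sum_{j\geq0}u^j\gamma_j\neq0,\quad
\gamma_j\in H^0(U,\Omega(r_j))[\lambda].
\]
Let $Q\in R$ have multiplicity $N-1$. In a suitable formal coordinate $x$ at
$Q$, depending on $t$, we have up to a constant
\[
f=x^N+c_2(t)x^{N-2}+\cdots+c_N(t),\qquad c_i(0)=0.
\]
Divide repeatedly by $f'=\partial f/\partial x$, and use
$e^{\lambda f}Bf'dx\equiv-\lambda^{-1}e^{\lambda f}B'dx$ modulo exact forms.
This reduces $\alpha$ to a unique form $e^{\lambda f}\sum_{i\leq N-2}y_ix^idx$
with $y_i\in\K((1/\lambda))[[t]]$. Collecting the $y_i$ for all $Q$, we get a
vector
\begin{equation}\label{jet}
y=\operatorname{jet}(g^{s_0}\gamma)+(\text{terms linear in $\gamma$ with a
further factor $t$ or $1/\lambda$}).
\end{equation}
Write $D=t\partial_t$. Since $D\alpha$ is exact,
\begin{equation}\label{GM}
Dy=-(\lambda E+E')y
\end{equation}
with matrices $E,E'$ over $t\K[[t]]$.

We also need a rescaled form of this equation. Suppose that in a coordinate
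$\hat x$ we have $f=\Delta(t)+t^wF$, where $F\in\K[[t^{1/M}]][\hat x]$ has
invertible leading coefficient. Use $\tau=\lambda t^w$ and $t$ as variables. In
the basis $e^{\tau F}\hat x^id\hat x$, $i\leq\deg F-2$, one division by $F'$
shows that the equation of constant classes is
\begin{equation}\label{scaled}
(t\partial_t+w\tau\partial_\tau+\tau E''+E''')Y=0,
\end{equation}
with matrices $E'',E'''$ over $\K[[t^{1/M}]]$. Hence, if
$Y=\sum t^\kappa Y_\kappa(\tau)$ with $\kappa$ bounded below, the $Y_\kappa$ up
to any given order together satisfy a system
$\tau\mathbf Y'=(\tau\mathbf A+\mathbf B)\mathbf Y$ with constant matrices. A
Laurent series $\sum\mathbf y_l\tau^l$ solving such a system has two
properties. It is of {\em exponential type}: $|\mathbf y_l|\leq c_0^l/l!$ for
large $l$. And its coefficients are {\em P-recursive}: the shifts of the
coordinate sequences, for large $l$, span a finite-dimensional space over
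$\K(l)$.

The next three lemmas show that these properties are hard to reconcile with the
global conditions on $\gamma$. We say that a section $\psi$ of $\Omega(r)$ has
{\em margin} $\delta$ if $\ord_p\psi+1+\langle r,e_p\rangle\geq\delta$ for all
$p\in S$.

\begin{Lem}\label{margin}
If $m<\infty$, there is a polynomial solution for which all $\gamma_j$ have a
common margin $\delta>0$.
\end{Lem}
{\em Proof:} If $\vartheta=0$, every solution will do. In general, the space of
admissible $\beta$ over $\K(s)$ for a given $r$ is cut out by the conditions at
finitely many orders. So only countably many such spaces occur. By Lemma
\ref{exist} and Baire's theorem, one $\beta\neq0$ gives a solution of type $r$
for a dense set of $r$ in some ball. We claim that the $h_j$ do not depend on
$r$ if the ball is small. The lemma follows, since each $\gamma_j$ then lies in
$\Omega(r_j)$ for all these $r$.

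Otherwise the difference of two solutions is a function
$g^s\sum_{j\geq j_0}u^jd_j$, regular at $P$, with $d_{j_0}\neq0$ and
$\ord_pd_j\geq-\langle r_j,e_p\rangle-\varepsilon$. Here $\varepsilon$ is as
small as we like. The function $d_{j_0}$ has no poles outside $S$. By counting
degrees it has no zeros there either, and
$|\ord_pd_{j_0}+\langle r_{j_0},e_p\rangle|\leq|S|\varepsilon$. An integer
vector close enough to a given rational subspace lies in it, so
$d_{j_0}=c(s)g^l$ with $l\in\Q^d$. For small $\varepsilon$ and $j\leq m$, the
quotient $d_{j_0+j}/d_{j_0}$ lies in $\cO(-2j\vartheta)$. Divide by
$c(s)t^{j_0}$ and take logarithms. Then
$\langle s-2j_0\theta+l,\log g\rangle$ extends modulo $t^{m+1}$ for general
$s$, contrary to the definition of $m$. \qed

\begin{Lem}\label{bochner}
Let $m<\infty$ and $\psi=\sum_{j\geq0}\tau^j\psi_j$, where the
$\psi_j\in H^0(U,\Omega(r_{mj}))$ have a common margin $\delta>0$. If the
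coefficients of $e^{\tau\rho}\psi$ are regular at $P$, and the jet of $\psi$ is
of exponential type, then $\psi=0$.
\end{Lem}
{\em Proof:} Real powers of $g$ have unitary multipliers. By the Dirichlet
principle there is a harmonic function $H$ on $U\setminus S$, with the
multipliers of $g^{-2m\vartheta}$, such that $H$ is bounded near $S$ and
$H-g^{-2m\vartheta}\rho$ is harmonic at $P$. The antiholomorphic form
$\mu=\bar\partial H$ is square integrable, and it is nonzero by the choice of
$\rho$. Put
\[
\tilde\psi=\sum\tau^jg^{r_{mj}}\psi_j/\dlog G,\qquad
e^{\tau H}\tilde\psi=\sum\tau^j\phi_j.
\]
The $\phi_j$ are smooth outside $S\cup R$ and satisfy
$\bar\partial\phi_j=\mu\phi_{j-1}$. At $S$ they are $O(|x|^\delta)$, with
derivatives $O(|x|^{\delta-1})$. Define $\phi_j'$ in the same way, after
subtracting from $\tilde\psi$ its principal parts at $R$ times a cut-off
function. Then $\phi_j'$ is smooth at $R$, and
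$\bar\partial\phi_j'-\mu\phi_{j-1}'$ is supported near $R$ and is
$O(c_0^j/j!)$.

Let $W$ be a real function with $W_{x\bar x}=c|\mu/d\bar x|^2$ for a constant
$c$. Let $\|\cdot\|$ be the $L^2$-norm of 1-forms with weight $e^W$, and put
$\nabla=e^{-W}\partial e^W$. For sections $\varphi_j$ with the multipliers of
$\phi_j$, integration by parts gives, when there are no boundary terms, the
Bochner--Kodaira identity
$\|\bar\partial\varphi_j\|^2=\|\nabla\varphi_j\|^2+c\|\mu\varphi_j\|^2$. Since
$\partial\mu=0$, it also gives
$\langle\bar\partial\varphi_j,\mu\varphi_{j-1}\rangle=
-\langle\bar\mu\varphi_j,\nabla\varphi_{j-1}\rangle$. Hence for real $b_j$ with
$b_0=b_{J+1}=0$,
\begin{equation}\label{ineq}
\sum_{j=0}^J\|\bar\partial\varphi_j-b_j\mu\varphi_{j-1}\|^2\geq
\sum_{j=0}^J(b_{j+1}^2-b_j^2+c)\|\mu\varphi_j\|^2,
\end{equation}
the difference being $\sum\|\nabla\varphi_j+b_{j+1}\bar\mu\varphi_{j+1}\|^2$.

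First take $W=-\delta\log|x|+O(1)$ at one point of $S$ and bounded elsewhere,
so that $c>0$. For $\Lambda>0$ put $b_j^2=\min(\Lambda j,c(J+1-j))$ and
$\varphi_j=b_1\cdots b_j\phi_j'$. All terms on the right of (\ref{ineq}) are
nonnegative, and the left side is bounded independently of $J$. Therefore
$\sum\Lambda^jj!\|\mu\phi_j'\|^2<\infty$ for every $\Lambda$.

Now let $W$ be a large positive multiple of $\log|x|$, up to $O(1)$, at the
points of $R$, and bounded elsewhere, so that $c\leq0$. In the new norm
$\sum\Lambda^jj!\|\mu\phi_j\|^2$ converges for every $\Lambda$. Take
$\Lambda=1-c$, $b_j^2=\Lambda j$ for $j\leq J$, and
$\varphi_j=b_1\cdots b_j\phi_j$. Then (\ref{ineq}) gives
\[
\sum_{j<J}\Lambda^jj!\|\mu\phi_j\|^2\leq
(\Lambda J-c)\Lambda^JJ!\|\mu\phi_J\|^2\longrightarrow0.
\]
Thus all $\phi_j$ vanish. \qed

\begin{Lem}\label{recur}
Let $\vartheta\notin\Q^d$. For all regular $r$ outside a meagre set the
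following holds. If $j_0\in\Z$, $j_1\geq1$, and the forms
$\psi_i\in H^0(C,\Omega(r_{j_0+ij_1}))$ have P-recursive jets, then $\psi_i=0$
for large $i$.
\end{Lem}
{\em Proof:} Let $F(r)$ be the space of jets of $H^0(C,\Omega(r))$, so that
$F(r+l)=g^{-l}F(r)$ for $l\in\Z^d$. Put $\vartheta'=2j_1\vartheta$. Choose,
independently of $r$, a sequence of $q\geq1$ and $l\in\Z^d$ such that
$\delta=l-q\vartheta'$ tends to $0$ and $\delta/|\delta|$ tends to a vector
$\mathbf b$.

Let $y_i$ be the jet of $\psi_i$, and suppose that it is not eventually zero.
For fixed $i$ put $r^*=r_{j_0}-i\vartheta'$ and
\[
z_n=g^{-nl}y_{i+nq}\in F(r^*+n\delta).
\]
The sequences $(y_i)$ and $(z_n)$ satisfy scalar linear recurrences with
polynomial coefficients, whose order is at most some $L_0$ independent of $q$,
$l$ and $i$. So for large $n$ any $L_0$ consecutive $z_n$ span the same space
$Z$. Likewise $L_0$ consecutive $y_i$ of large index cannot all vanish, so
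$Z\neq0$ for some $0\leq i<L_0$. Passing to a subsequence, we fix this $i$.

Choose a very large $n$ such that $n\delta$ is within $|\delta|$ of some
$l'\in\Z^d$. Then
\[
g^{l'}Z\subset\sum_{0\leq a<L_0}F\big(r^*+(n'+a)\delta+O(|\delta|)\big)
\qquad\text{for }|n'|\leq|\delta|^{-2}.
\]
A limit of unit vectors of these spaces is a jet $y\neq0$ which lies in
$F(r^*+\kappa\mathbf b)$ for every real $\kappa$. Let $h_\kappa\dlog G$ be a
corresponding form. For $\kappa'$ near $\kappa$, the difference
$h_{\kappa'}-h_\kappa$ is a global section of $\cO(r^*+\kappa\mathbf b)$.

If $d\geq2$, then outside a meagre set of $r$ the line $r^*+\R\mathbf b$ misses
the countably many points where such sections exist. So $h_\kappa$ is
independent of $\kappa$. Letting $\kappa\to\infty$, we see that it vanishes to
infinite order at a point of $S$, a contradiction.

If $d=1$, replace $g$ by its highest single-valued root. The sections then
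exist only at integer exponents, and they are multiples of powers of $g$.
Letting the exponent tend to $-\infty$, we find that $h_0$ has the same
expansion in powers of $g$ at all zeros of $g$. Thus $h_0$ is a rational
function of $g$. Its pole order at $Q\in R$ is then a multiple of $N$, and is
at most $N-1$. Hence $y=0$, again a contradiction. \qed

\medskip
We can now exclude irrational limits. Assume $\vartheta\notin\Q^d$, and let $w$
be the minimum of $m$ and of the numbers $N\ord(c_i)/i$ at all $Q\in R$.
Suppose first that $w<\infty$.

Give $t$ and $u$ the weight $1$ and $\lambda$ the weight $-w$. Equation
(\ref{scaled}) applies with $x=t^{w/N}\hat x$ and $Y_i=t^{(i+1)w/N}y_i$, and
its matrix has only nonnegative weights. Since (\ref{GM}) determines $y$ from
its value at $t=0$, the weights in $y$ are bounded below. So each homogeneous
component of $y$ is of exponential type and P-recursive.

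The same lower bound holds for $\gamma$. Otherwise take a monomial
$u^j\lambda^l$ of smaller weight in $\gamma$, with $j$ minimal and then $l$
maximal. Its coefficient is regular at $P$ because $w\leq m$, and has zero jet
by (\ref{jet}). So it vanishes. In what follows we may ignore the factors
$g^{s_0-2j\theta}$ in (\ref{jet}), since their jets and those of their inverses
are polynomials in $j$.

If $w=m$, use the solution of Lemma \ref{margin}. The component of $\gamma$ of
lowest weight is a monomial times a series in $\tau=\lambda u^m$ which
satisfies the hypotheses of Lemma \ref{bochner}. This is impossible.

If $w<m$, use Lemma \ref{exist} with $\pm r$ outside the meagre set of Lemma
\ref{recur}, and let $s_0$ be the exponent of $\omega^\sigma$. We claim that
every homogeneous component of $\gamma$ is a finite sum. Consider the lowest
one which is not. Since $t$, $1/\lambda$ and $\lambda t^m$ have positive
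weight, the lower components affect only finitely many monomials of this
weight, both at $P$ and in (\ref{jet}). So, with finitely many exceptions, its
coefficients are regular at $P$ and have P-recursive jets. This contradicts
Lemma \ref{recur} and proves the claim.

Now work at a point $Q$ where the minimum $w$ is attained, and give $x$ the
weight $w/N$. The part $f_*$ of $f$ of weight $w$ differs from $x^N$ and has no
term $x^{N-1}$. Therefore the least $h\geq1$ for which $f_*^{h/N}$ is a
rational function of $x$ and $t$ satisfies $h>1$ and $h\mid N$. Write
$\alpha=e^{\lambda f}\sum\lambda^lA_l\,dx$ and
\[
\phi=\sum_l(-\partial_f)^l(A_l/f')\in\K((x))[[t]],\qquad
\partial_f=(1/f')\partial_x.
\]
By the claim, each homogeneous component of $\phi$ is a rational function.
Moreover $\phi$ is the unique series free of $\lambda$ for which
$\alpha-e^{\lambda f}\phi\,df$ has a primitive in
$e^{\lambda f}\K((x))[\lambda][[t]]$. Since $D\alpha$ is exact, $\phi$ is
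independent of $t$ in the coordinate $f^{1/N}$. Thus
$\phi=\sum\phi_if^{i/N}$ with constant $\phi_i$. If $i$ were the least index
with $\phi_i\neq0$ and $h\nmid i$, the component of weight $iw/N$ would be
$\phi_if_*^{i/N}$ plus a rational function. So there is no such index, and at
$t=0$ the series $\phi$ is invariant under the rotation $\iota$ of order $h$ in
the coordinate $x$. Note that $G\circ\iota=G$.

At $t=0$ the definition of $\phi$ shows that $g^{-s_0}\phi$ is a rational
function on $C$, and that $\omega^\sigma=\phi\,\dlog G+d(g^{s_0}B_0)$ with
$B_0$ rational. The map $\iota$ and the form $d\phi/\phi$ are algebraic of
bounded degree, so the invariance holds for almost all $\nu$. Lift $\iota$ to a
local automorphism of $\tilde X$ with a fixed point. Its graph lies on a
compact curve with two maps $p_1\neq p_2$ to $X$, which agree at one point. The
form $p_1^*\omega^\sigma-p_2^*\omega^\sigma$ is holomorphic and is the
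differential of a meromorphic function, so it vanishes. The kernel of
$p_1^*-p_2^*$ on cohomology is defined over $\Q$, and hence contains $H^1(A)$.
Thus $p_1$ and $p_2$ induce the same map to $A$. This contradicts the
birationality of $X$ onto its image.

Therefore $w=\infty$, that is, $m=\infty$ and all $c_i$ vanish. Then $f_1$
vanishes on $R$, so $f_1/\dlog G$ is a section of
$T_C(-S)\otimes\cO(-2\vartheta)$ over $U$. We change the trivialization by its
flow to make $f_1=0$, and then in the same way $f_2=0$. Now $\log G$, and with
it the coordinate $x$ at $P$, is regular modulo $t^3$. So for almost all $\nu$
the family $\tilde X_t$ is equivariantly trivial modulo $t^3$ away from $S$. In
this trivialization $\omega+t\bar\omega$ becomes
$\omega+t\omega_1+t^2\omega_2$, where $\omega_j=g^{(1-2j)\theta}\eta_j$. At $S$
the function $\eta_j/\eta$ is a section of $\cO(-2j\vartheta)$, since this held
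in the original trivialization and is preserved by the flows. The form
$\omega_2$ is exact, say $\omega_2=d(g^{-3\theta}h)$. Since the limits of the
angles are nonnegative, $h\in H^0(C,\cO(-3\vartheta))=0$. Hence $\omega_2=0$.

Suppose that $\omega_1/\omega$ has a pole away from $S$. There a zero of
$\omega$ moves with nonzero velocity and keeps its multiplicity. As
$\omega_2=0$, this zero must be simple. The value of a local primitive of
$\omega+t\omega_1$ at the moving zero has the $t^2$-coefficient
$-\omega_1^2/2\omega'\neq0$, which $\Gamma$ multiplies by $\chi^{-3}\neq1$.
This is impossible, because the relative periods of $\omega+t\bar\omega$ are
linear in $t$. So $\eta_1/\eta\in H^0(C,\cO(-2\vartheta))=0$. But $\omega_1$ is
cohomologous to $\bar\omega$, which is not exact. This contradiction shows that
the limits of the $a_l$ are rational.

\medskip
From now on $\vartheta=0$. We replace the parameter $t$ by
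$t\exp(-2\sum\theta_if^{(i)})$, and call the new parameter $t$ again. On $U$ it
is a series $u+O(u^2)$ with regular coefficients. At $P$ it equals
$t_P(1+O(t^m))$, where $\xi$ and $t_P$ are regular coordinates. We define
$\alpha$, $\gamma$ and $y$ with respect to the new parameter. Then
$\gamma\in\mathcal H[\lambda][[t]]$ with $\mathcal H=H^0(U,\Omega(r))$, and
(\ref{jet}), (\ref{GM}) and (\ref{scaled}) hold as before.

We first show that $m=\infty$. Suppose not, and put $\tau=\lambda t^m$. Let
$\mathcal R\subset\K((1/\lambda))[[t]]$ be the complete local ring of power
series in $t$, $\tau$ and $1/\lambda$, and let $\mathfrak a=(t,1/\lambda)$. Let
$\mathcal N$ be the $\mathcal R$-module generated by the entries of $y$. By
(\ref{GM}), the operator $t^mD$ maps $\mathcal N$ into $\mathfrak a\mathcal N$,
and it raises the order with respect to the maximal ideal.

At $P$ write $f=f^++f^-$, with $f^+$ regular and $f^-=t^m(\rho+O(t))$. Since
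$dG(P)\neq0$, the closed form $d\Psi$ has a unique primitive $e^{\lambda f}B$
in which $B$ is a formal series in $t$ and $1/\lambda$, namely
\[
B=(\partial_x+\lambda f')^{-1}(g^{s_0}\gamma/dx).
\]
Computing this primitive in the coordinates $\xi,t_P$ shows that
$e^{\lambda f^-}B$ is regular. By Taylor's formula, the passage from $x,t$ to
$\xi,t_P$ is a series in $t$ and $t^mD$. So the vanishing of the principal part
of $\lambda e^{\lambda f^-}B$, together with (\ref{jet}), reads
\begin{equation}\label{system}
(I_0+I_1)\gamma=(0,y).
\end{equation}
Here $I_0$ is the injective map on $\mathcal H$ which takes the principal part
of $g^{s_0}\gamma/\dlog G$ and the jet of $g^{s_0}\gamma$. The operator $I_1$
is a series without constant term in $t$, $\tau$, $1/\lambda$ and $t^mD$, whose
coefficients are linear maps on $\mathcal H$. Apply a left inverse of $I_0$ and
iterate. We find that $y\neq0$ and that $\gamma$ lies in the completed tensor
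product $\mathcal H\hat\otimes\mathcal N$. Modulo $\mathfrak a\mathcal N$,
equation (\ref{system}) says that $e^{\tau\rho}\gamma$ is regular at $P$ and
that $g^{s_0}\gamma$ has the jet $y$. So it suffices to find a nonzero
$\K[[\tau]]$-linear map
\[
\Phi:\mathcal N/\mathfrak a\mathcal N\to\K[[\tau]]
\]
such that $\Phi(y)$ is of exponential type. Indeed, $\Phi(\gamma)$ then
contradicts Lemma \ref{bochner}.

We construct $\Phi$ from an explicit Turrittin decomposition. View $\mathcal R$
inside $\mathcal K=\K((\tau))((t^{1/M}))$, with $M$ sufficiently divisible. Let
$\mathcal M$ be the differential module over $\mathcal K$ given by (\ref{GM}).
It is the sum over $Q$ of the spaces $\mathcal K[x]dx$ modulo the image of
$d+\lambda df$. Around each critical point of the polynomial $f$, with critical
value $\Delta$, take the largest $t$-adic disc on which $f-\Delta=O(t^m)$. Two
such discs are equal or disjoint. Rescale one of them to the unit disc. Then
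$f=\Delta+t^mF$, and if the reduction of $F$ has degree $N'$, the disc contains
$N'-1$ critical points. A change of coordinate makes $F$ itself a polynomial of
degree $N'$. So the disc carries a module of rank $N'-1$ governed by
(\ref{scaled}). Restriction maps $\mathcal M$ horizontally to the sum of these
modules, by a matrix over $\K[1/\tau]((t^{1/M}))$. This map is onto, since
polynomials are dense in the functions on a finite union of disjoint closed
discs (Runge's theorem, see \cite[\S3.5]{Ray}). By comparing ranks it is an
isomorphism.

Let $\mathcal E$ be the ring of finite sums of terms $\tau^a(\log\tau)^l$ times
a series of exponential type. Each equation (\ref{scaled}) has a fundamental
matrix over $\mathcal E[[t^{1/M}]]$. So after adjoining the $\tau^a$ and
$\log\tau$ to $\K((\tau))$, the module $\mathcal M$ splits into lines with
connection $D+\lambda D\Delta$. We use the same $\Delta$ for discs whose
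critical values agree modulo $t^m$. Different $\Delta$ then give nonisomorphic
lines, since $\lambda D(\Delta-\Delta')$ has a pole in $t$ and a logarithmic
derivative has none. Consequently every nonzero submodule contains a nonzero
combination, with $D$-constant coefficients, of the fundamental solutions
belonging to one $\Delta$. The $D$-constants are series in fractional powers of
$t^m/\tau$. Using the adjugate of the restriction matrix, we see that every
nonzero submodule contains a vector $y^*\neq0$ with entries in
$\mathcal E((t^{1/M}))$.

We apply this to the vectors which satisfy all $\mathcal R$-linear relations
between the entries of $y$. They form a submodule by (\ref{GM}), and it is
nonzero because $y\neq0$. Then $y\mapsto y^*$ defines an $\mathcal R$-linear
map on $\mathcal N$. Take the coefficient of the lowest power of $t$ occurring
in $y^*$; this annihilates $\mathfrak a\mathcal N$. Then take a nonzero
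coordinate in the basis $\tau^a(\log\tau)^l$, $0\leq\operatorname{Re}a<1$, over
$\K((\tau))$, and multiply by a power of $\tau$. This gives $\Phi$, and proves
$m=\infty$.

Now $t$ and the $\hat g_i=\exp f^{(i)}$ are regular at $P$. We therefore have a
smooth projective curve over $\K[[t]]$ which deforms $C$, with disjoint
sections $S$ and with units $\hat g_i$ on their complement. It is defined over
a finitely generated $\K$-subalgebra of $\K[[t]]$. After resolving
singularities, it is the pullback of a family over a smooth irreducible variety
$B$ along an arc through a point $b_0$, with $\K(B)\subset\K((t))$. We enlarge
$k_0$ so that all this is defined over $k_0$.

For indeterminate $s$, the first de Rham cohomology of the punctured fibres,
twisted by $\hat g^s$, is a vector bundle with flat connection on $B$. For
regular $r$ the sections of $\Omega(r)$ form a subbundle $\mathcal F$. Let
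$\mathcal V\subset\mathcal F$ be the largest subbundle preserved by the
connection. It can be computed at the generic point, because a coherent sheaf
with a connection is locally free. Being an iterated kernel, it commutes with
extensions of differential fields. A polynomial solution of type $r$ is a
horizontal section of $\mathcal F$ along the arc. We claim that it lies in
$\mathcal V$.

Write $s=s_0+\lambda e$, with $s_0$ the generic point of a hyperplane
complementary to $e$, and extend scalars to
$\overline{\K(B)(s_0)}((1/\lambda))$. At a critical point $Q$ of $\hat g^e$ on
the generic fibre, choose $x$ with $\hat g^e=\hat g^e(Q)\exp(x^N)$. The
reduction used for (\ref{jet}) maps the cohomology to the span of the classes
\[
\hat g(Q)^se^{\lambda x^N}x^idx,\qquad 0\leq i\leq N-2,
\]
taken over all $Q$. It is onto, because jets can be prescribed. It is
bijective, because both spaces have dimension $\deg R$. Each of these classes
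spans a line with connection form $\langle s,\dlog\hat g(Q)\rangle$.

Suppose that two such lines become isomorphic along the arc, over the field
$\overline{\K((t))(s_0)}((1/\lambda))$. Then
$\langle s,\partial_t\log(\hat g(Q)/\hat g(Q'))\rangle$ is a logarithmic
derivative. So it has degree at most $0$ in $\lambda$ and, by taking the norm
of a leading coefficient, also in $s_0$. Hence it vanishes. The ratios
$\hat g_i(Q)/\hat g_i(Q')$ are then constant, and the two lines have the same
connection form on $B$. It follows that every subspace stable along the arc is
spanned by constant combinations of classes with equal connection forms, and so
is stable in all directions of $B$. Applied to the largest such subspace of
$\mathcal F$, this proves the claim.

We return to the individual $\nu$. For almost all of them we have a complex
family over $(B,b_0)$ and a tangent vector at $b_0$ which induces the
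deformation $\xi=x+tv_1$. The cohomology twisted by $\hat g^\theta$ and its
conjugates are eigenspaces in the cohomology of a family of cyclic covers. Call
$\sigma$ {\em good} if $[\omega^\sigma]$ remains of type $(1,0)$ under parallel
transport over $B$. By Lemma \ref{exist} and the claim, a generic $\sigma$
whose exponent has a regular limit is good for almost all $\nu$. The nonregular
points form a closed null set, so the measure of the good $\sigma$ tends to
$1$.

Let $V$ be the span of the orbit of $[\omega]$ under $\Pi=\pi_1(B,b_0)$. It is
defined over a number field. For good $\sigma$ the conjugate $V^\sigma$ is of
pure type $(1,0)$ or $(0,1)$, so $\Pi$ acts on it unitarily. Our families are
the fibres of a single algebraic family. By statement 5 of Lemma \ref{facts} we
may therefore assume that $\Pi$ and its action on
$H^1(C\setminus S,\Z[\Z^d])$ do not depend on $\nu$. Here the coefficients are
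twisted by the winding numbers of the $g_i$. The cohomology twisted by
$g^\theta$ is obtained by specializing to $q=(e^{2\pi i\theta_j})_j$.

Fix $\varpi\in\Pi$. By the Cayley--Hamilton theorem, an eigenvalue $\Lambda$ of
$\varpi$ on $V$ satisfies a monic equation $P_\varpi(q,\Lambda)=0$ with
coefficients in $\Z[q^{\pm1}]$, independent of $\nu$. So $\Lambda$ is an
algebraic integer with bounded conjugates, and $|\Lambda^\sigma|=1$ for good
$\sigma$. Thus the height of $(q,\Lambda)$ tends to $0$. By statement 4, this
point lies for almost all $\nu$ in a fixed torsion coset inside $P_\varpi=0$.
This coset is finite over its image in the $q$-coordinates, so $\Lambda^N=q^l$
with fixed $N\geq1$ and $l\in\Z^d$. Hence for almost all $\nu$ we have on $V$ a
fixed identity
\[
\prod_i(\varpi^N-q^{l_i})=0.
\]
The matrices of a finite set of generators of $\Pi$ and of their inverses,
together with $q^{\pm1}$, generate a finitely presented $\Q$-subalgebra of
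$\K$. Its defining relations hold for almost all $\nu$. For these $\nu$ the
identities hold for all $\varpi$ at once.

Fix such a $\nu$. All eigenvalues of $\Pi$ on $V$ are roots of unity of bounded
degree, so there are only finitely many traces. Since $V$ is semisimple,
Burnside's theorem shows that $\Pi$ acts on it through a finite group. By
statement 3, the class $[\omega]$ itself remains of type $(1,0)$ over $B$.

In particular $\omega$ extends, with constant class, to the first order
deformation $\xi=x+tv_1$. Over $U$ the extension is $\omega+t\,d(g^\theta h)$
with $h\in H^0(U,\cO(\theta))$. Since $\theta\to0$, the function $h$ is regular
on $U$. Regularity at $P$ means that $h$ has the principal part of
$v_1\eta/dx$. If no angle tended to $0$, we would have $\ord_p\eta+1>0$ on $S$,
and $\eta$ would be holomorphic on $C$. The only pole of $h\eta$ would then be
$P$, so its residue there would vanish, contrary to (\ref{res}). Hence some
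angle tends to $0$, and Theorem \ref{sphere} is proved.

\end{document}
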